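\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[center]{titlesec}
\titleformat{\section}[hang]{\normalfont\scshape\centering}{\thesection.}{1em}{}
\titleformat{\subsection}[hang]{\normalfont}{\thesubsection.}{1em}{}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{defi}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\hh}{\tilde h}
\newcommand{\lt}{\tilde\ell}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
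\numberwithin{equation}{section}

\title{\textsf{On the topology of the magnetic lines and the global stability of large Alfv\'en waves in $\R^3$}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textsc{Abstract.} An Alfv\'en wave is an exact solution of the incompressible magnetohydrodynamic system that travels along a uniform magnetic field and can have any shape and amplitude. Its global nonlinear stability, in the ideal case or uniformly in the dissipation, is known for small waves. We remove the smallness assumption and show that, outside a nowhere dense set of waves, stability is decided by the topology of the magnetic lines. First, if every magnetic line of the wave escapes to infinity and the wave has no bound state, then all nearby data give global solutions. The threshold does not depend on the common value $\eta\geq0$ of the viscosity and the resistivity, and for $\eta=0$ the solutions scatter. Second, bound states are absent for an open and dense set of the waves whose lines escape, while a single trapped line makes a wave unstable in Sobolev norms. The proof rests on a local energy decay estimate built from the magnetic lines.

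\section{Introduction}
We consider the Cauchy problem
\begin{equation}\label{MHD}\tag{MHD}
\left\lbrace\begin{aligned}
&\partial_tu+(u\cdot\nabla)u+\nabla p=\eta\Delta u+(b\cdot\nabla)b,\\
&\partial_tb+(u\cdot\nabla)b=(b\cdot\nabla)u+\eta\Delta b,\\
&\dive u=\dive b=0,\qquad (u,b)(0,\cdot)=(u_0,b_0),
\end{aligned}\right.
\end{equation}
in $\R^3$, for a velocity $u$ that vanishes at infinity and a magnetic field $b$ that tends to $e_1=(1,0,0)$. The viscosity and the resistivity have the same value $\eta\geq0$, and $\eta=0$ is ideal MHD.

\subsection{Global existence of solutions}
We call \emph{profile} a divergence-free field $V\in C_c^\infty(\R^3;\R^3)$, and we set $V_s:=e^{s\Delta}V$. Each profile gives an exact solution of \eqref{MHD}, the \emph{Alfv\'en wave} \cite{Al42}
\begin{equation}\label{wave}
u=b-e_1=\cA,\qquad \cA(t,x):=V_{\eta t}(x+te_1).
\end{equation}
There is no restriction on its size. Waves as large as the background field are observed in the solar wind, where they can even reverse the direction of the field \cite{Ka19}. The study of the linear stability of such Alfv\'enic states goes back to Chandrasekhar \cite{Ch56}.

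\medskip
The nonlinear theory has two branches. In the first one the wave is small and the dissipation is not used. Bardos, Sulem and Sulem \cite{BSS88} proved global existence for small localized perturbations of $(0,e_1)$ in ideal MHD. He, Xu and Yu \cite{HXY18}, Cai and Lei \cite{CL18} and Wei and Zhang \cite{WZ17} obtained such results uniformly in the dissipation. In the second branch the data are large and only $u_0-b_0$ is small. He, Huang and Wang \cite{HHW14} and Luc\`a and Pe\~na \cite{LP25} proved global existence in this regime without a background field, and \cite{LP25} used it to construct large solutions with magnetic reconnection. There the allowed size of $u_0-b_0$ comes from a Gr\"onwall argument and tends to zero with $\eta$. For recent work at small or zero resistivity we also refer to \cite{CiL25,CiL26}.

We ask when a \emph{large} wave is stable \emph{without} the help of dissipation. The answer involves two properties of the profile. Below, $\PP$ is the Leray projector.

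\begin{defi}\label{def:adm}
A profile $V$ is \emph{non-trapping} if no magnetic line, that is, no solution of $\dot y=e_1+V(y)$, stays bounded in forward time. Otherwise it is \emph{trapping}. A \emph{bound state} of $V$ with frequency $\tau\in\R$ is a non-zero divergence-free field $w\in L^2(\R^3;\mathbb C^3)$ such that
\[
i\tau w+\PP\big((e_1+V)\cdot\nabla w\big)=0 .
\]
A non-trapping profile with no bound state is called \emph{admissible}.
\end{defi}

Fix an integer $r\geq5$, write $\jp{y}=(1+|y|^2)^{1/2}$, and let
\[
\|f\|_X:=\sum_{k\leq r}\big\|\jp{x_1}\jp{x}\nabla^kf\big\|_{L^2}.
\]

\begin{thm}[\textbf{Global stability of large Alfv\'en waves}]\label{thm1}
Let $V$ be admissible. There are $\eps_0,s_0,C>0$, depending only on $V$ and $r$, with the following property. Let $\eta\geq0$, and let $u_0,b_0$ be divergence-free with
\[
\eps:=\|u_0-V\|_X+\|b_0-e_1-V\|_X\leq\eps_0 .
\]
Then \eqref{MHD} has a unique global solution with $(u,b-e_1)\in C([0,\infty);H^r)$, and
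\begin{align}
\|u(t)-\cA(t)\|_{H^1}+\|b(t)-e_1-\cA(t)\|_{H^1}&\leq C\eps\qquad\text{for all }t\geq0,\label{H1}\\
\|u(t)-\cA(t)\|_{H^r}+\|b(t)-e_1-\cA(t)\|_{H^r}&\leq C\eps\qquad\text{whenever }\eta t\leq s_0.\label{Hr}
\end{align}
If $\eta=0$, there are also fields $V^\pm$ with $\|V^+-V\|_X+\|V^-\|_X\leq C\eps$ such that
\begin{equation}\label{scatt}
\big\|u(t)\pm(b(t)-e_1)-2V^\pm(\cdot\pm te_1)\big\|_{H^{r-1}}\leq C\eps\jp{t}^{-1}.
\end{equation}
\end{thm}

\begin{remark}
Only the initial profile has to be admissible. Nothing is assumed about $V_s$ for $s>0$, so the wave is allowed to reconnect and acquire trapped lines on the resistive time scale $\eta^{-1}$.
\end{remark}

\subsection{Topology of the magnetic lines}
Null points and closed lines are trapped. On the other hand, non-trapping is not a smallness condition. It holds for every profile with $V\cdot e_1>-1$, however large. It also holds whenever $e_1+V$ is the image of $e_1$ under a compactly supported volume-preserving diffeomorphism, which may fold the lines back on themselves. Our second result says that bound states are exceptional.

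\begin{thm}[\textbf{Non-trapping waves}]\label{thm2}\
\begin{enumerate}
\item[(i)] Every profile with $\|V\|_{L^\infty}<1/3$ is admissible, whatever the size of its derivatives and of its support.
\item[(ii)] Let $B$ be an open ball. Among the non-trapping profiles supported in $\overline B$, the admissible ones form an open and dense set in the $C^\infty$ topology.
\end{enumerate}
\end{thm}

The topological hypothesis cannot be dropped.

\begin{thm}[\textbf{Trapping waves}]\label{thm3}
Let $V$ be trapping and let $\eps>0$. There are $T,\eta_0>0$ and divergence-free data, with $u_0,\,b_0-e_1\in C_c^\infty$ and $\|u_0-V\|_X+\|b_0-e_1-V\|_X\leq\eps$, such that for all $\eta\in[0,\eta_0]$ the solution exists on $[0,T]$ and
\[
\|u(T)-b(T)+e_1\|_{H^r}\geq\eps^{-1}.
\]
\end{thm}

Since $u-b+e_1=0$ for the wave \eqref{wave}, the three theorems give the following criterion.
\begin{quote}
\emph{Outside a nowhere dense set of profiles, an Alfv\'en wave is nonlinearly stable in ideal MHD if and only if all its magnetic lines escape to infinity.}
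\end{quote}
In particular, ideal MHD has open sets of data of arbitrarily large amplitude whose solutions are global and scatter. To our knowledge, this was not known.

\medskip
We now outline the proof of Theorem \ref{thm1}. The perturbation contains a counter-propagating wave $w$, which moves along the magnetic lines of the large wave and deforms it on the way. We must show that $w$ leaves.
\begin{itemize}
\item The non-trapping condition gives a function that increases along every magnetic line. Used in a weight, it absorbs the large stretching terms in the estimates for the derivatives of $w$.
\item The pressure is nonlocal and could send energy back upstream. It is not small, but it is a \emph{compact} function of $w$. Without bound states, compact terms are small after averaging in time.
\item This controls the solution up to a time of order $\eta^{-1}$. By then the two waves overlap only by $O(\eps\eta^2)$ in $L^2$, which is the size that the dissipation can handle.
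\end{itemize}
Several tools are borrowed. The weights are ghost weights in the sense of Alinhac \cite{Ali01}, used for small Alfv\'en waves in \cite{CL18}. A commutator that is positive up to a compact error is the idea of Mourre \cite{Mo81}. The time averaging is the RAGE theorem \cite{RS79}, applied to advection in \cite{CKRZ08}. For wave equations, non-trapping and spectral conditions govern local energy decay \cite{Ra69,MST20}, and large traveling waves were studied in \cite{AZ23}. Theorem \ref{thm2}(ii) is in the spirit of the instability of embedded eigenvalues \cite{AHS89}. Its proof, and that of Theorem \ref{thm3}, use the wave packets of \cite{FV91,LH91}.

\medskip
Two questions are not settled here.
\begin{itemize}
\item We do not know whether a non-trapping profile can have a bound state, nor whether it would then be stable.
\item We keep the viscosity equal to the resistivity. The extension to different values, asked for in \cite{LP25}, remains open.
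\end{itemize}

\section{Notations and preliminaries}
\noindent\textbf{Notations.} We write $\|\cdot\|$ for the norm of $L^2(\R^3)$, and $L^2_\sigma$ for the divergence-free fields in $L^2$. The constants $c,C$, and those implied by $\lesssim$, may depend on $V$ and $r$. They never depend on $\eta$, $\eps$ or $t$. The smooth cut-off $\chi_L$ equals $1$ for $|x|\leq L$ and vanishes for $|x|\geq2L$.

\subsection{Weights and inequalities}
Set $\gamma:=3/4$ and $\Gamma(y):=\int_0^y\jp{y'}^{-2\gamma}dy'$, which is a bounded function. For $R\geq1$ let
\[
h:=\jp{x_1/R},\quad \ell:=\jp{x/R},\quad \hh:=\jp{(x_1-t)/R},\quad \lt:=\jp{(x-te_1)/R},\quad \vartheta:=\jp{t/R}.
\]
\emph{Unless stated otherwise, $R=1$.} Uniformly in $R$ we have
\begin{equation}\label{peetre}
\vartheta\lesssim h\hh\leq\ell\lt,\qquad \lt\lesssim\vartheta\ell,\qquad \hh h^{-\gamma}\leq\vartheta+\ell^{1/4},\qquad h\hh^{-\gamma}\leq\vartheta+\lt^{1/4}.
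\end{equation}
If $\omega$ is a product of powers of these weights, the Sobolev embedding on unit balls gives
\begin{equation}\label{sob}
\|\omega f\|_{L^\infty}\lesssim\sum_{k\leq2}\|\omega\nabla^kf\|.
\end{equation}
Singular integrals are bounded on $L^2(\omega^2dx)$ when $\omega^2$ is a Muckenhoupt $A_2$ weight, and $\jp{x}^{2a}\in A_2$ for $|a|<3/2$; see \cite[Ch.~V]{St93}. The $A_2$ constant is invariant under translations and dilations, and the class is stable under geometric means. Hence, uniformly in $t$ and $R$,
\begin{equation}\label{CZ}
\|\omega\,\partial_i\partial_j\Delta^{-1}f\|\lesssim\|\omega f\|\qquad\text{for }\omega=\ell^a\lt^{a'},\quad a,a'\geq0,\quad a+a'<3/2,
\end{equation}
and the same holds for sums of such weights. Finally, $V_s\to V$ in $X$ as $s\to0$, and
\begin{equation}\label{heat}
|\nabla^kV_s(x)|\lesssim_k(1+|x|^2+s)^{-3/2}.
\end{equation}

\subsection{Els\"asser variables}
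We pass to the frame of the wave. Put $\kappa:=\eta/2$ and
\[
u(t,x)=(v+w)(2t,x+te_1),\qquad b(t,x)=e_1+(v-w)(2t,x+te_1).
\]
Then \eqref{MHD} becomes the following system for the divergence-free fields $v$ and $w$:
\begin{align}
\partial_tv+w\cdot\nabla v+\nabla q&=\kappa\Delta v,\label{v}\\
\partial_tw+(e_1+v)\cdot\nabla w+\nabla q&=\kappa\Delta w,\qquad q=\partial_i\partial_j(-\Delta)^{-1}(v_iw_j).\label{w}
\end{align}
The wave \eqref{wave} is $(v,w)=(V_{\kappa t},0)$. For given $v$, equation \eqref{w} is linear in $w$, and $\|w(t)\|$ is non-increasing. Since $-\Delta q=\dive(w\cdot\nabla v)$, for weights as in \eqref{CZ} we have
\begin{equation}\label{press}
\|\omega q\|\lesssim\|\omega\,v\otimes w\|,\qquad \|\omega\nabla^kq\|\lesssim\|\omega\nabla^{k-1}(w\cdot\nabla v)\|\quad(k\geq1).
\end{equation}
Thus $\nabla^kq$ involves only $k-1$ derivatives of $w$.

Suppose that $f$ and $Z$ are divergence-free and that $\partial_tf+Z\cdot\nabla f+\nabla\pi-\kappa\Delta f=H$. For a weight $\mu\geq0$, integration by parts gives
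\begin{equation}\label{energy}
\frac{d}{dt}\|\mu f\|^2+\kappa\|\mu\nabla f\|^2\leq\int\big[2\mu(\partial_t+Z\cdot\nabla)\mu+4\kappa|\nabla\mu|^2\big]|f|^2+4\int\mu|\nabla\mu||\pi||f|+2\int\mu^2|H||f|.
\end{equation}

We use the classical local theory (see \cite{ST83,BSS88}). Data in $H^r$ give a unique local solution. It can be continued while its $H^r$ norm stays bounded and, if $\kappa>0$, while its $H^1$ norm stays bounded. Data in $X$ give a solution that is continuous in $X$. To see this, apply \eqref{energy} with $\mu=\min(\jp{x_1},n)\min(\jp{x},n)$ and let $n\to\infty$. The pressure term is harmless because $|\nabla\mu|\lesssim\min(\jp{x},n)$, and the square of this weight is in $A_2$ uniformly in $n$. So all the weighted norms below are finite.

\subsection{The magnetic lines and the linear flow}
Given a profile $V$, let $U:=e_1+V$ and let $\Phi_t$ be the flow of $U$.

\begin{lem}[Escape function]\label{lem:escape}
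If $V$ is non-trapping, there is a smooth function $g$ with $|g-x_1|+|\nabla g|\lesssim1$ such that
\begin{equation}\label{escape}
(e_1+v)\cdot\nabla g\geq1/4\qquad\text{whenever }\|v-V\|_{L^\infty}\text{ is small enough}.
\end{equation}
\end{lem}
\begin{proof}
Let $V$ be supported in the closed ball $\overline B$. Every line that starts in $\overline B$ leaves it. It then moves with velocity $e_1$ and never returns. By compactness, no line spends more than some fixed time $T_0$ in $\overline B$. Set $g(x):=T^{-1}\int_0^T\Phi_t(x)\cdot e_1\,dt$. Then $g-x_1$ and $\nabla g$ are bounded, and for large $T$
\[
U\cdot\nabla g=T^{-1}(\Phi_T(x)-x)\cdot e_1\geq1-T_0\|V\|_{L^\infty}/T\geq1/2.\qedhere
\]
\end{proof}
Conversely, \eqref{escape} excludes bounded lines in both time directions. In particular, non-trapping is an open condition.

Let $\cL:=\PP(U\cdot\nabla)$. The equation $\partial_tw+\cL w=0$ is well posed in each $H^k\cap L^2_\sigma$ and conserves $\|w\|$. So it defines a unitary group $e^{-t\cL}$ on $L^2_\sigma$. By duality with smooth solutions, every distributional solution in $L^2_tL^2_\sigma$ is an orbit of this group. In particular, the bound states are exactly the eigenfunctions: $e^{-t\cL}w=e^{i\tau t}w$.

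\section{Global existence result}
\subsection{Local energy decay}
We first exploit the absence of bound states.

\begin{lem}\label{lem:rage}
Let $V$ be admissible, $\delta>0$ and $\chi\in C_c^\infty$. There are $1\leq T\leq R$ and $\eps_1>0$ with the following property. Let $I$ be an interval of length $T$, let $\kappa\leq\eps_1$, and let $v$ be divergence-free with $\sup_I\|v-V\|_X\leq\eps_1$. Then every solution $w\in C(I;L^2_\sigma)$ of \eqref{w} satisfies
\[
\int_I\|\chi w\|_{H^{-1}}^2\,dt\leq\delta\int_I\|\jp{x/R}^{-3}w\|^2\,dt .
\]
\end{lem}
\begin{proof}
For $a\in L^2_\sigma$, consider the operator $T^{-1}\int_0^T(\,\cdot\,,e^{t\cL}a)\,e^{t\cL}a\,dt$. The square of its Hilbert--Schmidt norm is $T^{-2}\int_0^T\!\int_0^T|(e^{(t-t')\cL}a,a)|^2dt\,dt'$. The spectral measure of $a$ has no atoms, so this tends to zero as $T\to\infty$, by Wiener's theorem. The map $f\mapsto\chi f$ is compact from $L^2$ to $H^{-1}$. Approximating it by maps of finite rank, we find $T\geq1$ such that
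\begin{equation}\label{rage}
\int_0^T\|\chi e^{-t\cL}f\|_{H^{-1}}^2\,dt\leq\frac\delta2\,T\|f\|^2\qquad\text{for all }f\in L^2_\sigma.
\end{equation}
Suppose that the lemma fails for this $T$. Then on $I=[0,T]$ there are solutions $w_n$, with $R_n\to\infty$, $\kappa_n\to0$ and $v_n\to V$ in $L^\infty_tX$, such that
\[
\int_I\|\jp{x/R_n}^{-3}w_n\|^2=1,\qquad\int_I\|\chi w_n\|_{H^{-1}}^2>\delta .
\]
Along a subsequence $w_n\rightharpoonup w$ in $L^2(I;L^2_{loc})$, and $\int_I\|w\|^2\leq1$. The limit solves $\partial_tw+\cL w=0$. Hence $w=e^{-t\cL}f$ with $T\|f\|^2\leq1$.

The pressures $q_n$ are bounded in $L^2(I;L^2_{loc})$. For the part of $v_n\otimes w_n$ inside a large ball this follows from the $L^2$ bound for singular integrals. For the rest, the kernel is $O(|y|^{-3})$, and $\int\jp{y}^{-3}|v_n||w_n|\leq\|v_n\|\|\jp{y}^{-3}w_n\|$. So $\partial_t(\chi w_n)$ is bounded in $L^2(I;H^{-2})$. By the Aubin--Lions lemma, $\chi w_n\to\chi w$ in $L^2(I;H^{-1})$. Now \eqref{rage} gives $\delta\leq\delta/2$, a contradiction.
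\end{proof}

The next estimate is the core of the proof. For a solution of \eqref{w} define
\[
E_k:=\|\hh\lt\,\nabla^kw\|,\qquad F_k:=\|\hh\lt\,h^{-\gamma}\nabla^kw\|.
\]
The bound on $E_k$ says that $w$ stays near the point $te_1$. The bound on $\int F_k^2$ is the local energy decay.

\begin{prop}\label{prop:led}
Let $V$ be admissible. There is $\eps_1>0$ with the following property. Let $\kappa\geq0$ and $\kappa t_0\leq1$, and let $v$ be divergence-free with $\sup_{[0,t_0]}\|v-V\|_X\leq\eps_1$. Then the solution of \eqref{w} with datum $w_0\in X$ satisfies
\[
\sum_{k\leq r}\Big(\sup_{[0,t_0]}E_k^2+\int_0^{t_0}F_k^2\,dt\Big)\lesssim\|w_0\|_X^2 .
\]
\end{prop}
\begin{proof}
We take $\eps_1\leq1$ so small that \eqref{escape} holds, and we use the weights
\[
\mu:=\hh\lt\,e^{-A\Gamma(g/R)},\qquad\varpi:=\lt\,(\vartheta+\ell^{1/4}).
\]
Note that \eqref{press} applies to $\varpi$. We have $(\partial_t+\partial_1)(\hh\lt)=0$ and $\jp{g/R}\simeq h$, and $|v|+|\nabla v|\lesssim h^{-2}$ by \eqref{sob}. So there is $A_0$, independent of $R$, such that for $A\geq A_0$
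\begin{equation}\label{mu}
(\partial_t+(e_1+v)\cdot\nabla)\mu\leq-\frac{cA}{R}\,\mu h^{-2\gamma},\qquad|\nabla\mu|\lesssim\frac\mu R\big(\hh^{-1}+Ah^{-2\gamma}\big).
\end{equation}
For fixed $A$, the second bound and \eqref{peetre} control the pressure term in \eqref{energy}:
\begin{equation}\label{pterm}
\int\mu|\nabla\mu||\nabla^kq||\nabla^kw|\lesssim_A\frac1R\|\varpi\nabla^kq\|\big(\vartheta^{-1}E_k+F_k\big).
\end{equation}
From \eqref{peetre} we also get, uniformly in $R$,
\begin{equation}\label{varpi}
\varpi\lesssim\jp{x_1}\jp{x}^{3/4}\,\hh\lt h^{-\gamma},\qquad\varpi\lesssim\vartheta^2\jp{x}^{5/4},\qquad\vartheta^2\ell^{-3}\lesssim\hh\lt h^{-\gamma}.
\end{equation}

\emph{Step 1: $k=0$.} In this step $A=A_0$, and the weights, including those in $E_0$ and $F_0$, have a large parameter $R$ to be chosen. Until that choice, the constants do not depend on $R$. By \eqref{energy}, \eqref{mu} and \eqref{pterm},
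\begin{equation}\label{level0}
\frac{d}{dt}\|\mu w\|^2+\frac cRF_0^2\leq\frac CR\|\varpi q\|^2+C\Big(\frac1{R\vartheta^2}+\kappa\Big)E_0^2 .
\end{equation}
Write $q=q^{in}+q^{out}$, according to $v=\chi_Lv+(1-\chi_L)v$. Since $|v|\lesssim\jp{x_1}^{-1}\jp{x}^{-1}$, the estimate \eqref{CZ} and the first bound in \eqref{varpi} give
\[
\|\varpi q\|\lesssim F_0,\qquad\|\varpi q^{out}\|\lesssim L^{-1/4}F_0 .
\]
Because $\dive w=0$,
\[
-\Delta q^{in}=\partial_i\partial_j(\chi_Lv_iw_j)=\dive\big(w\cdot\nabla(\chi_Lv)\big).
\]
We use the first expression at frequencies $|\xi|\leq1$ and the second one at $|\xi|\geq1$. As $v\in W^{2,\infty}$, we get $\|q^{in}\|\leq C_L\|\chi_{2L}w\|_{H^{-1}}$. For $|x|\geq8L$, the decay of the kernel gives $|q^{in}(x)|\leq C_L|x|^{-3}\|\chi_{2L}w\|_{H^{-1}}$. The second bound in \eqref{varpi} therefore yields
\[
\|\varpi q^{in}\|\leq C_L\vartheta^2\|\chi_{2L}w\|_{H^{-1}}.
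\]
Take $T,R,\eps_1$ from Lemma \ref{lem:rage} with $\chi=\chi_{2L}$, and suppose that $\kappa\leq\eps_1$ and $t\geq T$. Cover $[0,t]$ by subintervals of length $T$, with overlap at most two. On each of them $\vartheta$ varies by a bounded factor, since $T\leq R$. The lemma and the third bound in \eqref{varpi} give
\[
\int_0^t\|\varpi q\|^2\leq\big(CL^{-1/2}+C_L\delta\big)\int_0^tF_0^2 .
\]
Choose $L$ large and then $\delta$ small. This fixes $T$, $R$ and $\eps_1$. After integrating \eqref{level0}, the pressure term is absorbed by the left-hand side:
\[
E_0(t)^2+\int_0^tF_0^2\lesssim\|w_0\|_X^2+\int_0^t(\vartheta^{-2}+\kappa)E_0^2 .
\]
If $t\leq T$, or if $\kappa>\eps_1$, then $t\leq\max(T,\eps_1^{-1})$. In these cases the same inequality follows from \eqref{level0}, the bound $\|\varpi q\|\lesssim F_0\leq E_0$, and Gr\"onwall's lemma on a bounded interval. Since $\int_0^{t_0}(\vartheta^{-2}+\kappa)\lesssim1$, Gr\"onwall's lemma proves the claim for $k=0$. As $R$ is now a fixed number, we may return to $R=1$.

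\medskip
\emph{Step 2: $1\leq k\leq r$.} Apply \eqref{energy} to $\partial^\alpha w$, with $H=-[\partial^\alpha,v\cdot\nabla]w$, and sum over $|\alpha|=k$. The terms of $H$ with a single derivative on $v$ contribute at most
\[
C\int\mu^2|\nabla v||\nabla^kw|^2\leq C\int\mu^2h^{-2\gamma}|\nabla^kw|^2,
\]
with $C$ independent of $A$. We fix $A$ so large that \eqref{mu} absorbs them.

The other terms of $H$, and the terms of $\nabla^{k-1}(w\cdot\nabla v)$, are products $\nabla^jv\,\nabla^iw$ with $j\leq k$, $i\leq k-1$ and $i+j\leq k+1$. They satisfy
\begin{equation}\label{prod}
\big\|\jp{x_1}\jp{x}|\nabla^jv|\cdot\hh\lt h^{-\gamma}|\nabla^iw|\big\|\lesssim\sum_{m<k}F_m .
\end{equation}
Indeed, if $j\leq r-2$ we apply \eqref{sob} to the first factor. Otherwise $j\geq4$, so $i\leq k-3$, and we apply \eqref{sob} to the second factor. Now \eqref{prod} bounds the remaining part of $H$ in the norm $\|\hh\lt h^\gamma\,\cdot\,\|$. By \eqref{press} and \eqref{varpi}, it also bounds $\|\varpi\nabla^kq\|$. Using \eqref{pterm} we arrive at
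\[
\frac{d}{dt}\|\mu\nabla^kw\|^2+cF_k^2\leq C\sum_{m<k}F_m^2+C(\vartheta^{-2}+\kappa)E_k^2 .
\]
Gr\"onwall's lemma and induction on $k$ finish the proof.
\end{proof}

\begin{remark}\label{rem:unweighted}
Step 2 does not use the absence of bound states. Let $\kappa=0$, delete the factor $\hh\lt$ from $\mu$, $E_k$ and $F_k$, and take $\varpi=1$. The same computation then has no term in $E_k$ on the right. Since $F_0\leq\|w_0\|$, we obtain
\[
\sum_{k\leq r}\int_0^t\|h^{-\gamma}\nabla^kw\|^2\leq C\big(\|w_0\|_{H^r}^2+t\|w_0\|^2\big)
\]
whenever $v$ satisfies the inequality in \eqref{escape}. The constant depends only on $r$, $g$ and a bound for $\|v\|_X$.
\end{remark}

\subsection{Proof of the global stability}
\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\theta:=v-V_{\kappa t}$. Then $\|\theta(0)\|_X+\|w(0)\|_X\leq\eps$, and
\begin{equation}\label{theta}
\partial_t\theta+w\cdot\nabla\theta+\nabla q-\kappa\Delta\theta=-w\cdot\nabla V_{\kappa t}.
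\end{equation}
Take $\eps_1$ from Proposition \ref{prop:led}, and choose $s_0\leq1$ so that $\|V_s-V\|_X\leq\eps_1/2$ for $s\leq s_0$. Set $t_*:=s_0/\kappa$, with $t_*=\infty$ if $\kappa=0$.

\medskip
\emph{Step 1: times $t\leq t_*$.} Suppose that $\|\theta\|_X\leq\eps_1/2$ on $[0,t_0]$, where $t_0\leq t_*$. With $F:=\sum_{k\leq r}F_k$, Proposition \ref{prop:led} gives
\begin{equation}\label{wbound}
\sum_{k\leq r}\sup_{[0,t_0]}E_k+\|F\|_{L^2(0,t_0)}\lesssim\eps .
\end{equation}
We apply \eqref{energy} to $\partial^\alpha\theta$, for $|\alpha|\leq r$, with $\mu=h\ell\,e^{\Gamma(x_1-t)}$. Since $|w|\lesssim\eps\hh^{-2}$, for small $\eps$ we have
\[
(\partial_t+w\cdot\nabla)\mu\leq-\tfrac12\mu\hh^{-2\gamma},\qquad|\nabla\mu|\lesssim\mu\big(h^{-1}+\hh^{-2\gamma}\big).
\]
Let
\[
G:=\sum_{k\leq r}\|h\ell\,\hh^{-\gamma}\nabla^k\theta\|,\qquad\varpi':=\ell\,(\vartheta+\lt^{1/4}),\qquad\Omega:=h\ell\,\hh^{-\gamma}\cdot\hh\lt .
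\]
As in \eqref{pterm}, the pressure contributes at most $C\|\varpi'\partial^\alpha q\|(\vartheta^{-1}\|\theta\|_X+G)$. The source $H$ contributes at most $C\|h\ell\,\hh^\gamma H\|\,G$. Both $\varpi'$ and $h\ell\,\hh^\gamma$ are $\lesssim\Omega$, and \eqref{press} applies to $\varpi'$. So it suffices to use the bounds
\[
\|\Omega\,\nabla^jV_{\kappa t}\,\nabla^iw\|\lesssim F\quad(i\leq r),\qquad\|\Omega\,\nabla^j\theta\,\nabla^iw\|\lesssim\eps G\quad(i,j\leq r,\ i+j\leq r+1).
\]
The first follows from \eqref{heat}. For the second, one of $i,j$ is at most $r-2$, and we apply \eqref{sob} to that factor and use \eqref{wbound}. Therefore
\[
\frac{d}{dt}\sum_{|\alpha|\leq r}\|\mu\partial^\alpha\theta\|^2+cG^2\leq C(F+\eps G)\big(\vartheta^{-1}\|\theta\|_X+G\big)+C\kappa\|\theta\|_X^2 .
\]
For small $\eps$, Gr\"onwall's lemma and \eqref{wbound} give $\|\theta\|_X\lesssim\eps$ on $[0,t_0]$. If $\eps_0$ is small, this improves the assumption. By continuity the solution exists up to time $t_*$ and
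\begin{equation}\label{phase1}
\|\theta(t)\|_X+\|w(t,\cdot+te_1)\|_X\lesssim\eps\qquad\text{for }t\leq t_*.
\end{equation}
This proves \eqref{Hr}.

If $\kappa=0$, the solution is global and \eqref{H1} follows. Moreover $h\ell\,\hh\lt\gtrsim\jp{t}^2$, so \eqref{phase1} gives
\[
\|\partial_tv\|_{H^{r-1}}+\|(\partial_t+\partial_1)w\|_{H^{r-1}}\lesssim\|w\cdot\nabla v\|_{H^{r-1}}+\|v\cdot\nabla w\|_{H^{r-1}}\lesssim\eps\jp{t}^{-2}.
\]
Hence $v(t)$ and $w(t,\cdot+te_1)$ converge in $H^{r-1}$, at the rate $\eps/t$, to limits $V^+$ and $V^-$. These inherit the bound \eqref{phase1}, and \eqref{scatt} follows.

\medskip
\emph{Step 2: times $t\geq t_*$, for $0<\kappa\leq\kappa_0$.} Here $\kappa_0\leq s_0$ is a small constant to be chosen. Let $z:=(\theta,w)$ and
\[
\cN(t)^2:=\sup_{[t_*,t]}\|z\|_{H^1}^2+\kappa\int_{t_*}^t\|\nabla z\|_{H^1}^2 .
\]
We work on an interval where $\cN\leq1$. Fix a smooth non-increasing $\zeta$ that equals $1$ on $(-\infty,\frac12]$ and $0$ on $[\frac34,\infty)$. As $\zeta\geq0$ and $\zeta''$ is bounded, $(\zeta')^2\lesssim\zeta$. Set $\zeta_-:=\zeta(x_1/t)$ and $\zeta_+:=\zeta(1-x_1/t)$, so that $\max(\zeta_-,\zeta_+)=1$. We measure the part of each wave that lies on the side of the other one by
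\[
a^2:=\|\zeta_-w\|^2+\|\zeta_+\theta\|^2,\qquad y:=\|\zeta_-\nabla w\|^2+\|\zeta_+\nabla\theta\|^2 .
\]
By \eqref{phase1}, $a(t_*)\lesssim\eps t_*^{-2}\lesssim\eps\kappa^2$. We claim that
\begin{equation}\label{overlap}
\sup_{[t_*,t]}a^2+\kappa\int_{t_*}^ty\lesssim\kappa^4(\eps+\cN)^2 .
\end{equation}

Apply \eqref{energy} to $w$ with $\mu=\zeta_-$, and to $\theta$ with $\mu=\zeta_+$. Both $(\partial_t+\partial_1)\zeta_-$ and $\partial_t\zeta_+$ are at most $-|\zeta'|/(4t)$. Using $(\zeta')^2\lesssim\zeta$,
\[
-\frac{\zeta|\zeta'|}{2t}+\frac{4\kappa(\zeta')^2}{t^2}\leq\frac{(\zeta')^2}{t}\Big(\frac{4\kappa}{t}-c|\zeta'|\Big)\lesssim\frac{\kappa^3}{t^4}.
\]
The remaining transport terms and the pressure terms are at most $Ct^{-1}a\,(\|V_{\kappa t}\otimes w\|+\|\theta\otimes w\|)$. Let $\mathcal V:=|V_{\kappa t}|+|\nabla V_{\kappa t}|$. By \eqref{heat},
\begin{equation}\label{calV}
\mathcal V\lesssim\jp{\kappa t}^{-3/2}\zeta_-^2+t^{-3},\qquad\zeta_+\mathcal V\lesssim t^{-3}.
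\end{equation}
We also have $\|w\|\leq\eps$ and $\|\theta\otimes w\|\lesssim\|z\|_{L^\infty}a$. With $n:=\jp{\kappa t}^{-3/2}+\|z\|_{L^\infty}$, we obtain
\[
\frac{d}{dt}a^2+\kappa y\lesssim\frac nt\,a^2+\eps t^{-3}a+\kappa^3t^{-4}\cN^2\leq\Big(\frac nt+\frac1{\kappa^2t^3}\Big)a^2+\frac{\eps^2\kappa^2}{t^3}+\frac{\kappa^3\cN^2}{t^4}.
\]
Since $\|z\|_{L^\infty}\lesssim\|\nabla z\|_{H^1}$, we have $\int_{t_*}^tn^2\lesssim\kappa^{-1}$, and so $\int_{t_*}^t n(t')\,dt'/t'\lesssim(\kappa t_*)^{-1/2}\lesssim1$. Gr\"onwall's lemma now proves \eqref{overlap}.

The unweighted $H^1$ estimate for \eqref{theta} and \eqref{w} reads
\[
\frac{d}{dt}\|z\|_{H^1}^2+2\kappa\|\nabla z\|_{H^1}^2\lesssim\int|\nabla\theta||\nabla w||\nabla z|+\int\mathcal V|\nabla w|^2+\|\mathcal Vw\|\,\|\nabla z\|_{H^1}.
\]
At each point one of the two cut-offs equals $1$. So the first term on the right is at most
\[
Cy^{1/2}\|\nabla z\|_{L^4}^2\lesssim y^{1/2}\|\nabla z\|^{1/2}\|\nabla^2z\|^{3/2}.
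\]
We integrate in time, using H\"older's inequality and $y\lesssim\cN^2$ for this term, and \eqref{calV} for the other two. This gives
\begin{equation}\label{N}
\cN^2\lesssim\eps^2+\cN^{5/2}\Big(\kappa^{-3}\!\int y\Big)^{1/4}+\int y+\kappa^{-1}\cN\sup a+\kappa^2\cN(\cN+\eps),
\end{equation}
where the last term comes from the term $t^{-3}$ in \eqref{calV}. By \eqref{overlap},
\[
\cN^2\lesssim\eps^2+(\eps+\cN)^3+\kappa(\eps+\cN)^2 .
\]
If $\kappa_0$ and $\eps_0$ are small, a continuity argument gives $\cN\lesssim\eps$ for as long as the solution exists. So the solution is global and \eqref{H1} holds.

\medskip
\emph{Step 3: $\kappa>\kappa_0$.} We repeat the $H^1$ estimate with $\zeta_-\equiv1$ and $\zeta_+\equiv0$. The last term of \eqref{N} is then absent. The energy identity for $w$ gives $\sup a^2+\kappa\int y\lesssim\eps^2$. Hence $\cN^2\lesssim\eps^2+\cN^{5/2}\eps^{1/2}+\eps\cN$, with a constant that depends on $\kappa_0$ but not on $\kappa$. After reducing $\eps_0$, we conclude as before.
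\end{proof}

\begin{remark}
If $\eps_1$ and $\eps_0$ are small, then \eqref{escape} applies to $e_1+v-w$ for $t\leq t_*$. So the perturbed magnetic field has no null point and no closed line while $\eta t\leq s_0$.
\end{remark}

\section{Non-trapping and trapping waves}
\subsection{Wave packets and bound states}
Let $V$ be a profile and $D_t:=\partial_t+U\cdot\nabla$. Let $a_0\in C_c^\infty$ be a real vector field, and let $\varphi_0$ be a smooth real function near its support, with $\nabla\varphi_0\neq0$ and $a_0\cdot\nabla\varphi_0=0$. Define $\varphi$ and $a$ by solving, with these data,
\[
D_t\varphi=0,\qquad D_ta=\beta\nabla\varphi,\qquad\beta:=\frac{(a\cdot\nabla U)\cdot\nabla\varphi}{|\nabla\varphi|^2}.
\]
Since $D_t\partial_i\varphi=-\partial_iU\cdot\nabla\varphi$, we have $a\cdot\nabla\varphi=0$, and hence $D_t|a|=0$. The associated \emph{wave packet} is
\[
\psi_\lambda:=\curl\Big(\frac{a\times\nabla\varphi}{i\lambda|\nabla\varphi|^2}\,e^{i\lambda\varphi}\Big),\qquad\lambda\geq1.
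\]

\begin{lem}\label{lem:wkb}
There are smooth fields $a',a''$, independent of $\lambda$ and supported where $a$ is, such that
\[
\psi_\lambda=(a+\lambda^{-1}a')e^{i\lambda\varphi},\qquad D_t\psi_\lambda=\nabla\Big(\frac{\beta}{i\lambda}e^{i\lambda\varphi}\Big)+\lambda^{-1}a''e^{i\lambda\varphi}.
\]
Moreover $\|a''e^{i\lambda\varphi}\|_{H^{-r}}=O(\lambda^{-r})$ on bounded time intervals.
\end{lem}
\begin{proof}
The first formula follows from $\nabla\varphi\times(a\times\nabla\varphi)=|\nabla\varphi|^2a$. The second holds with $a''=D_ta'+i\nabla\beta$. For the last claim, integrate by parts $r$ times, using $\nabla\varphi\neq0$.
\end{proof}

\begin{lem}\label{lem:bound}
Let $V$ be non-trapping. Let $V'$ be a profile supported in $\overline B$, close to $V$ in $L^\infty$, with $\|V'\|_{C^r}\leq K$. If $w$ is a bound state of $V'$ with $\|w\|=1$ and frequency $\tau$, then
\[
\curl w=0\ \text{ outside }\overline B,\qquad\|w\|_{H^r}+|\tau|\leq C(V,B,K,r).
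\]
The set of all such pairs $(w,\tau)$ is precompact in $H^{r-1}\times\R$.
\end{lem}
\begin{proof}
Outside $\overline B$ we have $\partial_1(e^{i\tau x_1}\curl w)=0$. Every point outside $\overline B$ has a neighbourhood that can be translated to infinity, along $e_1$ or $-e_1$, without meeting $\overline B$. As $w\in L^2$, this forces $\curl w=0$ there.

Let $\cL'$ be the operator associated with $V'$, and let $f\in H^r\cap L^2_\sigma$. By the mean ergodic theorem, $T^{-1}\int_0^Te^{-i\tau t}e^{-t\cL'}f\,dt$ converges in $L^2$ to the projection $\Pi f$ of $f$ onto the eigenspace of frequency $\tau$. Remark \ref{rem:unweighted} then gives $\|h^{-\gamma}\nabla^k\Pi f\|\leq C\|f\|$ for $k\leq r$. Letting $f\to w$ in $L^2$, we get $\|w\|_{H^r(B')}\leq C$ on a larger ball $B'$. So $\curl w$ is bounded in $H^{r-1}$ and supported in $\overline B$. The bound on $w$ and the precompactness follow from $w=\curl(-\Delta)^{-1}\curl w$. Finally, $|\tau|=\|\cL'w\|\leq C$.
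\end{proof}

\subsection{Proof of the absence of bound states}
\begin{proof}[Proof of Theorem \ref{thm2}]
(i) The profile is non-trapping, because $U\cdot e_1\geq2/3$. Suppose that $w$ is a bound state. It is in $H^1$ by Lemma \ref{lem:bound}, and
\[
i\tau w+U\cdot\nabla w+\nabla q=0,\qquad q=\partial_i\partial_j(-\Delta)^{-1}(V_iw_j).
\]
By Plancherel's theorem, $\|q\|\leq\|V\|_{L^\infty}\|w\|$. Multiply the equation by $R\arctan(x_1/R)\,\overline w$, integrate, take the real part and let $R\to\infty$. We get
\[
0=\int(1+V\cdot e_1)|w|^2+2\re\int q\,\overline w\cdot e_1\geq(1-3\|V\|_{L^\infty})\|w\|^2,
\]
which is impossible.

\medskip
(ii) \emph{Openness.} Let $V$ be admissible and let $V'$ be close to $V$ in $X$. Then $V'$ is non-trapping. Proposition \ref{prop:led}, with $\kappa=0$ and $v\equiv V'$, shows that $\int_0^\infty\|\chi_Le^{-t\cL'}f\|^2dt<\infty$ for every $L$ and every divergence-free $f\in C_c^\infty$. If $w$ is a bound state of $V'$, then for all $t$
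\[
|(f,w)|=|(e^{-t\cL'}f,w)|\leq\|\chi_Le^{-t\cL'}f\|\,\|w\|+\|f\|\,\|(1-\chi_L)w\|.
\]
Let $t\to\infty$ along a suitable sequence, and then $L\to\infty$. This gives $(f,w)=0$ for all such $f$, so $w=0$, a contradiction.

\medskip
\emph{Density.} Let $V$ be non-trapping and supported in $\overline B$. Let $\mathcal B$ be the set of pairs $(w,\tau)$, where $w$ is a bound state of $V$ with $\|w\|=1$ and frequency $\tau$. We may assume that $\mathcal B$ is not empty. It is compact in $H^{r-1}\times\R$, by Lemma \ref{lem:bound}. We will add to $V$ a small oscillation that makes every bound state radiate.

Fix $(w,\tau)\in\mathcal B$. There are $x_0\in B$ and a real vector $d$ with $d\cdot(d\cdot\nabla)w(x_0)\neq0$. Otherwise the symmetric part of $\nabla w$ would vanish in $B$, and $\curl w$ would be constant there. Since $\curl w$ is continuous and vanishes outside $\overline B$, we would get $w=0$.

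Choose $\xi\neq0$ orthogonal to $d$ and to $U(x_0)$. As $U(x_0)\neq0$, there is $\varphi_0$ near $x_0$ with $U\cdot\nabla\varphi_0=0$ and $\nabla\varphi_0(x_0)=\xi$. Let $a_0(x)$ be the projection of $d$ onto $\nabla\varphi_0(x)^\perp$, multiplied by a bump function $m\geq0$ supported in a ball of small radius $\varrho$ around $x_0$. By \eqref{escape}, there is $T$ such that the packet is supported outside $\overline B$ at times $\pm T$. Define
\[
\Lambda(w,\tau):=\int_{-T}^Te^{i\tau t}\int(a_0\cdot\nabla w)\cdot a(t)\,dx\,dt .
\]
Again by \eqref{escape}, the supports of $a_0$ and $a(t)$ meet only for $|t|\lesssim\varrho$, and $\varphi(t)=\varphi_0$ on their intersection. As $\varrho\to0$,
\[
\Lambda(w,\tau)=\big(d\cdot(d\cdot\nabla)w(x_0)+o(1)\big)\iint m(x)\,m(\Phi_{-t}(x))\,dx\,dt .
\]
So $\Lambda(w,\tau)\neq0$ for small $\varrho$. By compactness there are finitely many packets $\psi^1,\dots,\psi^J$ whose functionals $\Lambda_1,\dots,\Lambda_J$ have no common zero in $\mathcal B$. We can use the same $T$ for all of them.

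Choose $1\leq n_1\ll n_2\ll\dots\ll n_J$ so that, for $j\neq k$ and $|t|\leq T$, the phases $n_j\varphi^j(t)\pm n_k\varphi_0^k$ have no critical point on the common support of the two packets. Put
\[
W_\lambda:=\lambda^{-r}\sum_{j=1}^J\re\psi^j_{n_j\lambda}(0).
\]
These are profiles supported in $B$. They are bounded in $C^r$ and tend to zero in $C^{r-1}$ as $\lambda\to\infty$. In particular $V+W_\lambda$ is non-trapping for large $\lambda$.

Suppose that, along a sequence $\lambda\to\infty$, the profile $V+W_\lambda$ has a bound state $(w_\lambda,\tau_\lambda)$ with $\|w_\lambda\|=1$. By Lemma \ref{lem:bound}, $w_\lambda$ is bounded in $H^r$, and a subsequence of $(w_\lambda,\tau_\lambda)$ converges in $H^{r-1}\times\R$ to some $(w,\tau)\in\mathcal B$. The field $f:=e^{i\tau_\lambda t}w_\lambda$ solves $D_tf+\nabla\pi=-W_\lambda\cdot\nabla f$ for some $\pi$. With $\psi:=\psi^j_{n_j\lambda}$, Lemma \ref{lem:wkb} gives
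\[
\frac{d}{dt}\int f\cdot\overline\psi=-\int(W_\lambda\cdot\nabla f)\cdot\overline\psi+O(\lambda^{-r-1}).
\]
At times $\pm T$ the field $\psi$ is the curl of a field supported outside $\overline B$, where $\curl f=0$. So $\int f\cdot\overline\psi=0$ at these times. Integrating over $[-T,T]$ and multiplying by $\lambda^r$, we find
\[
\int_{-T}^T\!\int(\lambda^rW_\lambda\cdot\nabla f)\cdot\overline\psi\,dx\,dt=O(\lambda^{-1}).
\]
By the Riemann--Lebesgue lemma, only the term in which the phases cancel survives on the left, and the left-hand side tends to $\frac12\Lambda_j(w,\tau)$. Thus $\Lambda_j(w,\tau)=0$ for every $j$, a contradiction.

So $V+W_\lambda$ is admissible for all large $\lambda$. Admissibility does not depend on $r$, and $r$ can be taken arbitrarily large. This proves density in $C^\infty$.
\end{proof}

\subsection{Proof of the instability}
\begin{proof}[Proof of Theorem \ref{thm3}]
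Let $B$ be an open ball containing the support of $V$. Some point of $B$ has a bounded forward orbit, while the points of $B$ downstream of the support escape to infinity. As $B$ is convex, $\sup_B|D\Phi_T|\to\infty$ as $T\to\infty$. Since $\det D\Phi_T=1$, the operator norms satisfy $|D\Phi_T^{-1}|\geq|D\Phi_T|^{1/2}$.

Hence, given $K$, we can find $T$, a unit vector $\xi$ and a small ball in $B$ on which $|(D\Phi_T)^{-\top}\xi|\geq K$. Take $\varphi_0=\xi\cdot x$, and take $a_0\perp\xi$ supported in this small ball, with $\|a_0\|=1$. Then $\|a(T)\|=1$, and $|\nabla\varphi(T)|\geq K$ on the support of $a(T)$. Consider the data
\[
v_0=V,\qquad w_0=\delta\lambda^{-r}\re\psi_\lambda(0).
\]
We have $\limsup_{\lambda\to\infty}\|w_0\|_X\leq C_B\delta$, where $C_B$ depends only on $B$ and $r$. We fix $\delta:=\eps/(4C_B)$.

Let $0\leq\kappa\leq\lambda^{-3}$. Note that $\|w_0\|_{H^3}=O(\lambda^{-2})$, because $r\geq5$. By the $H^3$ energy estimate for $(v-V,w)$, for large $\lambda$ the solution exists on $[0,T]$ and $\|v-V\|_{L^\infty}=O(\lambda^{-2})$ there. By Lemma \ref{lem:wkb}, $\re\psi_\lambda$ solves \eqref{w} up to a gradient and the error
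\[
\re\big(\lambda^{-1}a''e^{i\lambda\varphi}+(v-V)\cdot\nabla\psi_\lambda-\kappa\Delta\psi_\lambda\big),
\]
which is $O(\lambda^{-1})$ in $L^2$. The $L^2$ energy estimate gives
\[
\|\delta^{-1}\lambda^rw(T)-\re\psi_\lambda(T)\|=O(\lambda^{-1}).
\]
Let $|\alpha|=r$. Moving the derivatives onto a test function, we deduce that
\[
e^{-i\lambda\varphi(T)}\partial^\alpha w(T)\longrightarrow\tfrac\delta2\,(i\nabla\varphi(T))^\alpha\,a(T)
\]
in the sense of distributions near the support of $a(T)$, uniformly in $\kappa\leq\lambda^{-3}$. By lower semicontinuity of the norm, $\|w(T)\|_{H^r}\geq c\,\delta K^r$ for all large $\lambda$, with $c$ depending only on $r$. Choose first $K$ and then $\lambda$ large. Since $u-b+e_1=2w$, the theorem follows, with $T/2$ in place of $T$ and $\eta_0=2\lambda^{-3}$.
\end{proof}

\end{document}
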